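# Essential singularity at the ordering transition of the two-dimensional long-range XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar rotors with couplings decaying as $r^{-2-\sigma}$, $7/4<\sigma<2$, have been predicted to pass from a Berezinskii-Kosterlitz-Thouless (BKT) phase to an ordered one, with a magnetization that vanishes as a double exponential. We determine the critical behavior rigorously for the lattice version of the action behind this prediction, with vortices included and at a fixed weak long-range coupling. The double-exponential law does not hold. Instead, $\ln m\simeq-B(J-J_c)^{-1/2}$, where $J$ is the stiffness. At $J_c$ the correlations decay, in an integrated sense, as $r^{\sigma-2}(\ln r)^{-2}$, with an amplitude that we compute exactly. Below $J_c$ their exponent has a square-root cusp, whose amplitude is tied to $B$ by a universal relation. The proof rests on a convergent renormalization group that treats vortices and long-range bonds together.

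## I. Introduction

Long-range (LR) couplings $r^{-d-\sigma}$ can change the universality class of a transition and can stabilize order in low dimension [1]. By Sak's criterion [2], they matter when $\sigma<2-\eta$, where $\eta$ is the anomalous dimension of the short-range (SR) system. The $2d$ XY model is special, since its $\eta$ varies along a line of fixed points. It is known to order at low temperature for $\sigma<2$ [3]. The question here is how this order disappears.

Giachetti, Defenu, Ruffo and Trombettoni [4,5] studied the problem with a lowest-order renormalization group (RG). For $7/4<\sigma<2$ they found an intermediate BKT phase. Matching their flow to a Gaussian theory of the ordered phase, they predicted

$$\ln m\sim-e^{B(T_c-T)^{-1/2}}.\tag{1}$$

Vortex screening has since been added to the perturbative flow [6]. Another treatment finds a BKT phase for every $\sigma$ [7], while simulations have been read as showing a single second-order transition for $\sigma<2$ [8].

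Flows of Kosterlitz type [9] also arise in dissipative and LR quantum chains [10]. The usual scaling argument applied to them suggests a single exponential rather than (1). Rigorous results are available for SR systems. They include the existence of the BKT phase [11], the critical line of the Coulomb gas [12], the correlations of the Villain model [13] and, in a recent preprint, the essential singularity of the XY correlation length [14]. We know of no controlled derivation of the singularity at the LR ordering transition for fixed couplings.

This paper gives one. We use the polymer RG of Refs. [12,15], and we make the LR term local with an auxiliary field, as in Ref. [16]. The main obstacle is that this term is local in the spin variables, whereas rigorous RG treatments of vortices use the dual ones. We keep the spin variables and remove vortex pairs one at a time by a Gaussian shift. Related shifts appear in Refs. [11,13].

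Section II defines the model and states the result. Section III sets up the RG, Sec. IV solves the flow, and Sec. V derives the observables. The estimates are proved in the appendices.

## II. The model

On a square torus $\Lambda$, place angles $\theta_x$ on the sites and integers $n_e$ on the edges. Let $A=\nabla\theta+2\pi n$, and let $q=dn$ be the vortex charges on the plaquettes. The action is

$$S=\frac J2\sum_eA_e^2+E_c\sum_pq_p^2-\frac g2\sum_{x\ne y}\frac{\cos(\theta_x-\theta_y)}{|x-y|^{2+\sigma}},\tag{2}$$

with the power law summed over periodic images. This is the lattice form of the action with spin waves and vortices in Sec. VI of Ref. [5]. Only the SR term has Villain form, and the LR cosine is kept exactly. We set

$$\varepsilon=2-\sigma,\qquad J_\sigma=1/(2\pi\varepsilon),\qquad \ell_j=400L^j,$$

where $L$ is a large integer fixed in Appendix B. The torus has side $\ell_N$.

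Let $G_N(x)=\langle\cos(\theta_x-\theta_0)\rangle$ and $m_N^2=|\Lambda|^{-1}\sum_xG_N(x)$. We write $G$ and $m$ for any limit points as $N\to\infty$. We measure the decay of $G$ through

$$\Upsilon(r)=g\sum_{|x|>r}|x|^{-\sigma}G(x).$$

A decay $G\sim r^{-\eta}$ with $\eta>\varepsilon$ gives $\Upsilon\sim r^{\varepsilon-\eta}$. Accordingly, $\eta$ denotes any limit point of $\varepsilon-\ln\Upsilon(r)/\ln r$ as $r\to\infty$.

**Theorem.** *For each $\sigma_1\in(7/4,2)$ there is a constant $M$ with the following property. Let $\sigma_1\le\sigma<2$, $E_c\ge0$ and $E_c+1/\varepsilon\ge M$. For every sufficiently small fixed $g>0$ there are $J_c$ and $B>0$ such that:*

*(i) $m=0$ for $J\le J_c$ and $m>0$ for $J>J_c$. As $J\downarrow J_c$,*

$$\ln m=-\frac{B+o(1)}{\sqrt{J-J_c}}.\tag{3}$$

*(ii) At $J=J_c$, as $r\to\infty$,*

$$\Upsilon(r)=\frac{4+o(1)}{\pi\varepsilon^2\ln r}.\tag{4}$$

*(iii) As $J\uparrow J_c$,*

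$$\eta=\varepsilon+\Big(\frac{\pi\varepsilon}B+o(1)\Big)\sqrt{J_c-J}.\tag{5}$$

The hypothesis covers every $\sigma\in(7/4,2)$ at small vortex fugacity, which is the regime of Refs. [4,5]. It also covers the ordinary Villain weight, $E_c=0$, when $\sigma$ is close to 2.

Equation (4) is the integrated form of

$$G(r)\simeq\frac{2}{\pi^2(2-\sigma)^2g}\,\frac{1}{r^{2-\sigma}(\ln r)^2},$$

whose amplitude does not involve the SR couplings. Equations (3) and (5) give the universal relation

$$\lim_{\delta\downarrow0}\big[\eta(J_c-\delta)-(2-\sigma)\big]\,\ln m(J_c+\delta)=-\pi(2-\sigma).\tag{6}$$

## III. Field-theoretical approach

Appendix A writes $|x|^{-2-\sigma}=\sum_j\mathcal J_j(x)$ for $x\neq0$. Each $\mathcal J_j$ is nonnegative and positive definite, and has range $\ell_{j+1}/8$. Let $\chi$ be a complex Gaussian field whose real and imaginary parts are independent with covariance $\sum_j\mathcal J_j$. Up to a constant, the LR Boltzmann factor is the average of $\exp[\sqrt g\sum_x\mathrm{Re}\,\bar\chi_xe^{i\theta_x}]$.

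We expand around stiffness $J_\sigma$. A polymer at scale $j$ is a union of blocks of side $\ell_j$, and blocks that touch are connected. For $j\le N-1$, integrating out the shorter scales gives the exact identity

$$\frac Z{Z_0}=\exp\Big(|\Lambda|\sum_{i<j}\frac{e_i}{\ell_i^2}\Big)\int d\mu_j\sum_X\prod_YK_j(Y).\tag{7}$$

Here $Z_0$ is a Gaussian normalization and $\mu_j$ is the measure of the remaining fields. The sum runs over polymers containing all vortices, and the product over their connected components.

Two activities are marginal. Both live on single vortex-free blocks $\Box$:

$$O^s_j=-\frac{J_\sigma}4\sum_{x\in\Box}\sum_{e\ni x}A_e^2,\qquad O^h_j=e^{-\Gamma_{<j}(0)/2J_\sigma}\sum_{x\in\Box}\mathrm{Re}\,\bar\chi_xe^{i\theta_x}.$$

The kernel $\Gamma_{<j}$ is the part of $(-\Delta)^{-1}$ already integrated. We write $K_j=s_jO_j^s+h_jO_j^h+R_j$ and $v=(s,h)$. Initially

$$s_0=J/J_\sigma-1,\qquad h_0=\sqrt g,\qquad \|R_0\|=O(|v_0|^2+\bar y),$$

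where $\bar y\le Ce^{-c(E_c+1/\varepsilon)}$ measures the vortex fugacity.

We also split $K=K^0+K^-+K^+$, and likewise $R$. Here $K^0$ is the value at $\chi=0$, $K^-$ is the part odd in $\chi$, and $K^+$ is the rest.

The RG has four properties. Constants in (a) and (b) depend only on $\sigma_1$. Later ones may depend on $\sigma$, but not on $j$, $N$, $J$ or $g$ unless indicated.

**(a) Contraction** (Appendix B). In a fixed small ball the RG map is analytic, and

$$v_{j+1}=v_j+\mathfrak l_jR_j,\qquad R_{j+1}=\mathcal C_jR_j+\mathcal N_j(K_j),\tag{8}$$

with $\|\mathfrak l_j\|\le C$, $\|\mathcal C_j\|\le1/8$ and $\mathcal N_j=O(\|K_j\|^2)$. The map commutes with $\chi\to-\chi$ and preserves independence of $\chi$. The energy $e_j$ is a bounded linear function of the even part of $K_j$. The numbers $v_j$ and $e_j$ do not depend on $N$, so we may study the flow on $\mathbb Z^2$.

**(b) Gaussian line** (Appendix C). There is an analytic family of $\chi$-independent trajectories, labeled by $\hat s$, with $s_j=\hat s+O(\hat s^2)$ and $R_j=O(\hat s^2)$ for all $j$. Given any trajectory in the ball, let $\hat s_j$ label the member with the same $s_j$. Let $d_j$ be the distance between the even parts of the two remainders. Then

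$$d_{j+1}\le\tfrac12d_j+C\|K_j^-\|^2,\qquad|\hat s_{j+1}-\hat s_j|\le Cd_j.\tag{9}$$

**(c) Normal form** (Appendix C). With $\gamma_E$ Euler's constant, put

$$c_\sigma=(\sqrt8\,e^{\gamma_E})^{-\varepsilon},\qquad a=\pi^2\varepsilon c_\sigma\ln L,\qquad b=\tfrac12\varepsilon\ln L.$$

There are analytic coordinates $(u,z)=(bs,\sqrt{ab}\,h)+O(\|R\|+|v|^2)$, respecting the parity in $\chi$, in which one RG step reads

$$u'=u+z^2+\dots,\qquad z'=z+uz+\dots\tag{10}$$

The omitted terms are analytic and $O(|v|^3+|v|\|R\|+\|R\|^2)$.

Call a state *regular* if

$$\|R\|\le C|v|^2,\qquad\|R^-\|\le C|v||h|,\qquad\|R^+\|\le Ch^2.$$

By the symmetries in (a), $\mathcal N^-=O(\|K\|\|K^-\|)$ and $\mathcal N^+=O(\|K\|\|K^+\|+\|K^-\|^2)$. Hence (8) preserves regularity while $v$ is small. It also restores the last two bounds exponentially fast whenever $h$ varies slowly. For regular states,

$$u'=u+z^2+O(|v|^3),\qquad z'=z\,[1+u+O(|v|^2)].\tag{11}$$

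**(d) Correlations** (Appendix D). Let $W_j$ be the averaging kernel in Eq. (A2), and let $G_0(x)\simeq c_\sigma|x|^{-\varepsilon}$ be the spin-wave correlation at stiffness $J_\sigma$. Suppose that the flow is regular for $C\ln(1/|v_j|)$ steps before $j$. Suppose also that it stays $O(|v_j|)$ for $n$ further steps, where $n$ is the least integer with $L^{-2n}\le|h_j|^3$. Then, for large $N$,

$$g\,(W_j,G_N)=h_j^2\,\big[(W_j,G_0)+O(|v_j|)\big].\tag{12}$$

## IV. The renormalization group flow

### A. Initial condition

For $g=0$ we have $K^-=0$ and $d_0=O(\bar y)$. By (9), $\hat s_j$ converges to a limit $s_0+O(\bar y)$ that is continuous in $s_0$. Choose $s_0=s_*$ so that this limit vanishes. The resulting trajectory is $O(\bar y2^{-j})$.

The linearized flow along it is a summable $O(\bar y)$ perturbation of the linear part of (8). Its iterates are therefore bounded, and $\partial v_j/\partial v_0=1+O(\bar y)$. This matrix is diagonal by parity. We choose $M$ so that these corrections are small.

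Complex deviations of size $c/j_0$ stay $O(1/j_0)$ for $j_0$ steps. Cauchy's estimate then bounds the nonlinear corrections by $Cj_0$ times the squared initial deviation. Take $j_0=\lceil\ln^2g\rceil$ and $s_0-s_*=O(\sqrt g)$. At scale $j_0$, as $g\to0$,

$$z=z_0(1+o(1)),\qquad\frac{dz}{dJ}=o(1),\qquad\frac{du}{dJ}=\frac b{J_\sigma}\big(1+O(\bar y)+o(1)\big),\tag{13}$$

where $z_0=\sqrt{abg}\,(1+O(\bar y))$. Equation (8) also gives $R=O(g)$ and $dR/dJ=O(\sqrt g)$. The state is thus regular, and $u$ sweeps $[-4z_0,-z_0/4]$ as $J$ varies.

These estimates, and hence the theorem, also hold if $g$ varies in proportion to $J$, since then $dh_0/dJ=O(\sqrt g)$. For $E_c=0$ this is a change of temperature.

### B. The critical trajectory

Set $p_\pm=z\pm u$ and $k=p_+p_-=z^2-u^2$. From (11),

$$p_\pm'=p_\pm(1\pm z)+O(|v|^3),\qquad k'=k+O(|v|^4).\tag{14}$$

Consider the cone $|p_+|\le p_-/2$. Within it, once $|p_+/p_-|\ge1/4$, the ratio keeps its sign and grows in modulus. The values of $J$ for which the flow leaves through either side therefore form two disjoint, nonempty open sets. Some value $J_c$ belongs to neither.

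Write $p_j$ for $p_-$ on this trajectory. By (14), $p_j\asymp(j-j_0+1/z_0)^{-1}$. Since $k_j\to0$, we get $|k_j|\le C\sum_{i\ge j}p_i^4\le Cp_j^3$, so that $p_+=O(p_j^2)$. Hence $p_{j+1}=p_j-p_j^2/2+O(p_j^3)$, and

$$z_j\simeq-u_j\simeq1/j,\qquad k_j=O(j^{-3}).\tag{15}$$

### C. Nearby trajectories

From now on $g$ is fixed and $J=J_c+\delta$ with $\delta\to0$. Let $\Delta$ denote the difference from the critical trajectory. By (13), at scale $j_0$ we have

$$|\Delta p_-|\le2|\Delta p_+|,\qquad\|\Delta R\|\le Cp_j|\Delta p_+|.\tag{16}$$

While (16) holds and $|\Delta p_+|\ll p_j$, analyticity gives

$$\Delta p_+'=(1+p_j/2)\Delta p_++O(\mathcal E),\qquad\Delta p_-'=(1-p_j)\Delta p_--\tfrac12p_j\Delta p_++O(\mathcal E),$$

where $\mathcal E=(p_j^2+|\Delta p_+|)|\Delta p_+|$. It also gives $\|\Delta R'\|\le\frac12\|\Delta R\|+Cp_j|\Delta v|$. These bounds reproduce (16), and they show that

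$$p_{j+1}\Delta p_+'=p_j\Delta p_+\,\big[1+O(p_j^2+|\Delta p_+|)\big].\tag{17}$$

Take $j_1=\lfloor|\delta|^{-2/5}\rfloor$. By induction, $|\Delta p_+|\le C_g|\delta|j$ up to scale $j_1$. Indeed, $\sum_jp_j^2=O(z_0)$, while $\sum_{j\le j_1}|\Delta p_+|$ and $|\Delta p_+|/p_j$ are $O(|\delta|j_1^2)\to0$.

At fixed $j$, the quotient $p_j\Delta p_+/\delta$ has a two-sided limit as $\delta\to0$. By (17), these limits converge as $j\to\infty$ to a number $k_1>0$, which is also the limit of the quotient at $j=j_1$. Since $j_1^{-3}=o(\delta)$, we find at scale $j_1$

$$k=k_1\delta\,(1+o(1)),\qquad z\simeq-u\simeq1/j_1.\tag{18}$$

### D. The two sides of the transition

*Case $\delta>0$.* While $k>0$ and $|u|\le2/j_1$, we have $|v|\le Cz$. Therefore

$$u'-u=(u^2+k)(1+o(1)),\qquad|k'-k|\le Cj_1^{-2}(u'-u).$$

The total change of $k$ is $O(j_1^{-3})=o(\delta)$. Since $j_1\sqrt\delta\to0$, the number of steps needed to reach $u=1/j_1$ is asymptotic to $\int_{\mathbb R}du/(u^2+k_1\delta)$.

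Afterwards $p_-/p_+$ stays small by (14), and $p_+'\ge p_++cp_+^2$. So $z$ climbs back to $z_0$ in $O(j_1)$ further steps. This happens, with $u\approx z_0$, at the scale

$$j_*=\frac{\pi+o(1)}{\sqrt{k_1\delta}}.\tag{19}$$

*Case $\delta<0$.* Fix a small $\tau>0$. As long as $z\ge\tau|u|$, the same estimates hold with constants depending on $\tau$. The flow thus reaches $z\simeq\tau|u|$ with $u<0$ and $k\simeq k_1\delta$.

From there, $z$ decreases by a factor $1-|u|/2$ or better at each step, so $\sum z^2\le C\tau^2|u|$. By (9), all later changes of $u$ are bounded by $C(\tau^2|u|+u^2)$, which closes the induction. Letting $\delta\to0$ and then $\tau\to0$, we obtain for all large $j$

$$z_{j+1}/z_j=1-\sqrt{k_1|\delta|}\,(1+o(1)).\tag{20}$$

## V. Magnetization and correlations

Appendix E shows that $G_N$ is nonnegative and increases with $J$ and with each LR coupling. It also shows that

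$$c\,\ell_j^\varepsilon m_N^2\le(W_j,G_N)\le C\ell_j^\varepsilon m_N^2+C/g.\tag{21}$$

With (12), the first inequality gives $m^2\le Ch_j^2/(g\ell_j^\varepsilon)$. At $J_c$ we let $j\to\infty$ and find $m=0$, which extends to $J<J_c$ by monotonicity. For $\delta>0$ we take $j=j_*$ and find $m^2\le C\ell_{j_*}^{-\varepsilon}$.

For the lower bound we compare with a weaker model, whose flow stays small for longer. Multiply all $\mathcal J_j$ with $j\ge j_*$ by $z_0$. This amounts to replacing $\chi$ by $\sqrt{z_0}\,\chi$ in $K_{j_*}$, which does not increase $\|R\|$. It leaves $u\approx z_0$ and reduces $z$ to $z_0^{3/2}+O(z_0^2)$.

By (10), $z'=z(1+u)+O(z_0^3)$, so $z$ returns to $z_0$ within $Cz_0^{-1}\ln(1/z_0)$ steps. Meanwhile $k$ changes by much less than $z_0^2$, so $u^2$ gains about $z_0^2$. Regularity is restored along the way.

Perform this reduction three times in all. We arrive at a scale $j\le j_*+C_g$ with $u\asymp z\asymp z_0$ and with LR coupling $gz_0^3$. Equation (12) for the weakened model, followed by monotonicity, gives for the original model

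$$g\,(W_j,G_N)\ge c/z_0.$$

For small $g$ this exceeds the constant in the second inequality of (21). Hence $m^2\ge c_g\ell_{j_*}^{-\varepsilon}$. The two bounds give $\ln m=-\frac12\varepsilon j_*\ln L+O_g(1)$. Together with (19) and monotonicity in $J$, this proves (i), with

$$B=\frac{\pi\varepsilon\ln L}{2\sqrt{k_1}}.\tag{22}$$

By (13) and (17), $k_1\approx2z_0b/J_\sigma$. Thus $B=(32c_\sigma\varepsilon^2g)^{-1/4}(1+O(\bar y)+o(1))$ as $g\to0$.

We turn to the correlations. Let $t_j=\ell_j/8$. By (A2), $\sum_{i\ge j}W_i(x)$ equals $\omega|x|^{-\sigma}$ for $|x|\ge t_j$, and is at most $CW_j(x)$ for $|x|\le t_j$. Also $(W_j,G_0)\to2\pi\omega c_\sigma\ln L$. Therefore

$$\omega\Upsilon(t_j)=\sum_{i\ge j}g\,(W_i,G)+O(h_j^2).\tag{23}$$

At $J_c$, Eqs. (12) and (15) give

$$\Upsilon(t_j)\simeq\frac{2\pi c_\sigma\ln L}{ab\,j}=\frac4{\pi\varepsilon^2j\ln L}.$$

Since $\Upsilon$ is monotone, (ii) follows.

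For small $\delta<0$, the sum in (23) is of order $h_j^2/\sqrt{k_1|\delta|}$ and dominates the error. By (20), $\eta-\varepsilon\simeq2\sqrt{k_1|\delta|}/\ln L$. With (22), this proves (iii). ∎

## VI. Conclusions

We have determined the critical behavior of model (2) at its ordering transition and on both sides of it. The parabolic flow of Refs. [4,5] survives all higher-order terms and the presence of vortices. The law (1) does not.

The source of the discrepancy can be seen heuristically. In Ref. [5], $\ln m$ is computed from the kernel $g|k|^\sigma$ alone, with an exponentially small effective $g$. The stiffness term dominates that kernel except at very small momenta. Keeping it gives $\int d^2k/(Jk^2+g|k|^\sigma)\propto\ln(1/g)$ in place of $1/g$, which removes one exponential.

We expect the same correction for the LR XXZ chain, to which Eq. (1) was extended in Ref. [5], but we have not proved it. Our proof requires weak $g$ and a Villain SR term. It does not cover the cosine models simulated in Ref. [8], the vortex-unbinding transition, or $\sigma\le7/4$.

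## Appendix A: Scale decomposition

We follow Ref. [17]. Let $f\ge0$ be an even Schwartz function with Fourier transform supported in $[-1,1]$ and $\int_0^\infty tf(t)\,dt=1$. Define $P_t(2-2\cos\alpha)=\sum_nf(t(\alpha-2\pi n))$. Then $P_t$ is a polynomial of degree at most $t$, and $\int_0^\infty tP_t(\lambda)\,dt=1/\lambda$ on $(0,4]$. Hence $\Gamma=(-\Delta)^{-1}$ is the sum of

$$\Gamma_j=\tfrac12\int_{t_j}^{t_{j+1}}tP_t(-\Delta/2)\,dt,$$

with lower limit $0$ when $j=0$. These kernels act on sites, edges or plaquettes. They are positive semidefinite and have range $t_{j+1}$. The part $t<1$ gives $\Gamma_0\ge\gamma_0>0$. For every $p$,

$$\hat\Gamma_{\ge j}(k)\le C_p|k|^{-2}(1+\ell_j|k|)^{-p},\qquad\hat\Gamma_{<j}(k)\le C\ell_j^2.\tag{A1}$$

It follows that $\Gamma_{<j}(0)=(2\pi)^{-1}\ln\ell_j+O(1)$. For $p\ge1$, both $\nabla^p\Gamma_j$ and $\nabla^p\Gamma_{\ge j}$ are $O(\ell_j^{-p})$. The operator $\rho_j=1+\Delta\Gamma_{<j}\ge0$ has range $t_j+1$, and $\nabla^p\rho_j=O(\ell_j^{-2-p})$.

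Let $w$ be the convolution square of a smooth, radial, nonnegative bump. Take it supported in the unit disk, with $\int_0^\infty r^{1+\sigma}w(r)\,dr=1$. Set

$$\mathcal J_j(x)=\int_{t_j}^{t_{j+1}}\frac{w(x/t)}{t^{2+\sigma}}\frac{dt}t,\qquad W_j(x)=\int_{t_j}^{t_{j+1}}\frac{w(x/t)}{t^{\sigma}}\frac{dt}t,\qquad\omega=\int_0^\infty r^{\sigma-1}w(r)\,dr,\tag{A2}$$

with lower limit $1$ when $j=0$. Poisson summation gives $0\le\hat{\mathcal J}_j(k)\le C_p\ell_j^{-\sigma}(1+\ell_j|k|)^{-p}$. None of these constants depends on $L$.

**The measures.** Let $\Pi=1-\nabla\Gamma\nabla^*$ and $\Pi_j=\Pi-d^*\Gamma_{<j}d=\rho_j\Pi$. The measure $\mu_j$ sums over $n$ modulo gradients with weight $e^{-2\pi^2J_\sigma(n,\Pi_jn)}$, and sets $\theta=\vartheta-2\pi\Gamma\nabla^*n$. Here $\vartheta$ is Gaussian with covariance $\Gamma_{\ge j}/J_\sigma$, plus a uniform global phase. The field $\chi$ has covariance $\mathcal J_{\ge j}$. For $j=0$ this is the Villain measure at stiffness $J_\sigma$.

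The smoothed phase gradient is

$$A_j=A-2\pi d^*\Gamma_{<j}q=\nabla\vartheta+2\pi\Pi_jn.$$

We use two identities. First, $\mu_j$ is obtained from $\mu_{j+1}$ by inserting $e^{-2\pi^2J_\sigma(q,\Gamma_jq)}$ and adding independent fluctuations $(\zeta,\zeta')$ to $(\theta,\chi)$. Their covariances are $\Gamma_j/J_\sigma$ and $\mathcal J_j$, and $\mathbb E$ denotes their average. Under this addition,

$$A_j=A_{j+1}+\nabla\zeta+2\pi d^*\Gamma_jq.\tag{A3}$$

Second, for an integer edge field $n'$, let $T(\theta,n)=(\theta-2\pi\Gamma_{<j}\nabla^*n',\,n+n')$. Then

$$\int F\,d\mu_j=\int e^{-2\pi J_\sigma(n',A_j)-2\pi^2J_\sigma(n',\rho_jn')}\,F\circ T\;d\mu_j,\qquad A_j\circ T=A_j+2\pi\rho_jn'.\tag{A4}$$

To see this, shift $n$ by $n'$ and $\vartheta$ by $2\pi\Gamma_{\ge j}\nabla^*n'$, and use $\Pi_j+\nabla\Gamma_{\ge j}\nabla^*=\rho_j$. The map $T$ changes the configuration only within distance $t_j+1$ of the support of $n'$.

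## Appendix B: Renormalization procedure

We prove (7) and (a). In this appendix $C$ is independent of $L$ and $\sigma$. We choose, in order, a small $\kappa$, a large $L$ and a large $D$.

### 1. Norms

Let $|X|$ be the number of blocks of $X$, and $X^*$ its neighborhood of radius $\ell_j/4$. Let $\bar X$ be the smallest polymer at scale $j+1$ containing $X$. A connected $X$ is *small* if $|X|\le4$. Any other connected $X$ has $|\bar X|\le\frac45|X|$. Indeed, $|\bar X|\le4$ when $|X|\le L$, and $|\bar X|\le C|X|/L$ otherwise.

An activity $K(X)$ depends only on the fields in $X^*$. It is invariant under integer gauge transformations, joint rotations of $e^{i\theta}$ and $\chi$, and the conjugation $(\theta,n,\chi)\to(-\theta,-n,\bar\chi)$. It is covariant under the lattice symmetries that preserve the blocks.

Put $d_\chi=1+\sigma/2$. The norm of a variation $(f,f')$ of $(\theta,\chi)$ is the maximum over $X^*$ of

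$$\sqrt{J_\sigma}\,\ell_j^p|\nabla^pf|\quad(p\le2),\qquad\ell_j^{d_\chi+p}|\nabla^pf'|\quad(p\le1).$$

Let $|F|_j$ be the sum, over $r\le3$, of the norm of the $r$-th derivative of $F$ divided by $r!$. It is submultiplicative and does not increase on passing to the next scale. Large fields are controlled by

$$Q_j(X;A,\chi)=\sum_{x\in X^*}\sum_{p=0}^3\ell_j^{2p}\big(J_\sigma|\nabla^pA|^2+\ell_j^\sigma|\nabla^p\chi|^2\big),\qquad Q_j(X)=Q_j(X;A_j,\chi).$$

This form is additive over components. With $|q|=\sum_p|q_p|$, define

$$\|K\|=\sup_{X\text{ connected}}D^{|X|}\sum_{q\text{ in }X}e^{\nu|q|}\sup|K(X)|_j\,e^{-\kappa Q_j(X)}.\tag{B1}$$

A vortex is in $X$ if its four corners are. The inner supremum is over configurations whose vortices at distance less than $\ell_j$ from $X$ are exactly $q$. We take $\nu=C_1J_\sigma/L^2+2\ln L$, with $C_1$ fixed below. The norms of $O_j^s$ and $O_j^h$ are bounded uniformly in $j$, because $e^{-\Gamma_{<j}(0)/2J_\sigma}\asymp\ell_j^{d_\chi-2}$.

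### 2. The initial activity

Put $y=e^{-E_c-\pi^2\gamma_0J_\sigma}$. To compensate, replace $\Gamma_0$ by $\Gamma_0-\gamma_0/2\ge\Gamma_0/2$ in the Coulomb factor of the first step. This only changes constants below. Define

$$K_0(X)=\prod_{\Box\subset X}\Big[\prod_{x\in\Box}\Big(e^{-\frac14s_0J_\sigma\sum_{e\ni x}A_e^2+h_0\mathrm{Re}\,\bar\chi_xe^{i\theta_x}}\prod_{p\ni x}y^{q_p^2/4}\Big)-\mathbf 1_{\text{no vortex touches }\Box}\Big].$$

Expanding the Boltzmann factor over blocks gives (7) for $j=0$.

In (B1), a charged plaquette contributes at most $(ye^\nu)^{|q_p|}$. Half of this power controls the sum over $q$. The other half gives a factor $\bar y=(ye^\nu)^{1/8}$ to each block touched. Expanding the exponentials then yields $\|R_0\|=O(|v_0|^2+\bar y)$. For large $L$ we have $ye^\nu\le L^2e^{-E_c-\pi^2\gamma_0J_\sigma/2}$, which is the bound on $\bar y$ stated in Sec. III.

### 3. Gaussian estimates

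Let $U$ be a connected polymer at scale $j+1$, and let $X\subset U$ contain its vortices $q$. We claim

$$e^{-2\pi^2J_\sigma(q,\Gamma_jq)}\,\mathbb E\,e^{\kappa Q_j(X)}\le C_L^{|U|}e^{\kappa Q_{j+1}(U)}.\tag{B2}$$

Take a smooth cutoff $\phi$ equal to $1$ within $\ell_{j+1}/8$ of $U$ and to $0$ beyond $\ell_{j+1}/5$. Put $\beta=\nabla(\phi\zeta)+2\pi d^*\Gamma_jq$. By (A3), $\sum_{X^*}|A_j|^2\le\sum_{U^*}|A_{j+1}+\beta|^2$. Summation by parts produces no boundary term, so

$$2|(A_{j+1},\beta)|\le\tfrac14\ell_{j+1}^2\sum_{U^*}|\nabla A_{j+1}|^2+C\ell_{j+1}^{-2}\sum_{U^*}\big(\zeta^2+|\Gamma_jq|^2\big).$$

In the other terms of $Q_j$, bound the square of a sum by twice the sum of squares. The factor $2$ is absorbed by the gain $L^{-2}$ or $L^{-\sigma}$. Using (A1) for the vortex terms, we get

$$Q_j(X)\le Q_{j+1}(U)+CJ_\sigma(q,\Gamma_jq)+\mathcal Q(\zeta,\zeta').$$

By the Fourier bounds of Appendix A, the positive quadratic form $\mathcal Q$, multiplied by the covariance, has operator norm at most $C$ and trace at most $C_L|U|$. Gaussian integration gives (B2) for small $\kappa$.

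For small $X$ we use (A3) directly. The fluctuation form on $X^*$ has trace at most $C$, so

$$\mathbb E\,e^{\kappa Q_j(X)}\le C\exp\big[3\kappa Q_j(X;A_{j+1},\chi)+C\kappa J_\sigma\min\{|q|^2,(q,\Gamma_jq)\}\big].\tag{B3}$$

The lattice Sobolev inequality gives $Q_j(X;A_{j+1},\chi)\le CL^{-2}Q_{j+1}(U)$.

### 4. The RG map

For small $Y$, let $c(Y)$ be $\mathbb EK(Y)$ at zero background and without vortices. Put $e_j=\sum_{Y\supset\Box}c(Y)/|Y|$. Define

$$K'(U)=e^{-2\pi^2J_\sigma(q,\Gamma_jq)}\sum_{X,\mathcal Y}\mathbb EK(X)\prod_{Y\in\mathcal Y}\big(e^{-c(Y)}-1\big).\tag{B4}$$

Here $X$ contains the vortices, and $K(X)$ is the product over its components. The set $\mathcal Y$ consists of small polymers, and the closure of $X\cup\bigcup\mathcal Y$ is $U$. By finite range, (B4) factorizes over the components of $U$. Summing over $U$ gives (7) at scale $j+1$.

We make one modification. Consider a term with $\mathcal Y=\emptyset$, $X$ small, and charges of both signs. Pick a positive and a negative charge, and let $n'$ be the unit string along a shortest dual path between them. Replace the term by its transform under (A4) at scale $j+1$, averaged uniformly over all choices.

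The new term has $|q|$ smaller by 2, and it still depends only on the fields in $U^*$. The map $T$ does not affect the other components. Thus (7) remains exact.

To bound (B4), apply (B2) and use $|U|\le\sum|\bar Y|$. This sum runs over all pieces, meaning the components of $X$ and the members of $\mathcal Y$. A term then contributes to the norm at most

$$e^{-|U|}\prod_{\text{pieces}}C\|K\|\,(eC_LD)^{|\bar Y|}D^{-|Y|}.$$

For large $D$, the factors in this product sum over connected $Y\subset U$ to at most $C_L'|U|\,\|K\|$. The expansion therefore converges uniformly in a small ball, and it defines an analytic map $K'=\mathcal LK+O(\|K\|^2)$. The modified linear terms are bounded next.

### 5. The linear part

Direct integration gives $\mathcal LO_j^s=O_{j+1}^s$ and $\mathcal LO_j^h=O_{j+1}^h$. For general $K$, each $U$ is the closure of at most $CL^2$ small polymers. There are four kinds of terms.

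*Polymers that are not small.* Each gains $(C_LD^{-1/5})^{|X|}$, so their total is as small as we wish.

*Small polymers with charges of one sign.* Here $(q,\Gamma_jq)\ge|q|^2[(2\pi)^{-1}\ln L-C]$. By (B3), the total is at most $CL^2e^{-J_\sigma(\pi\ln L-C)}\|K\|$. This is small for large $L$ because $\pi J_\sigma\ge\pi J_{\sigma_1}>2$. This is where $\sigma>7/4$ is needed.

*Small polymers with charges of both signs.* The string has length at most $C\ell_j$. Hence

$$2\pi J_\sigma|(n',A_{j+1})|\le CL^{-1}\sqrt{J_\sigma Q_{j+1}(U)}\le\tfrac\kappa2Q_{j+1}(U)+CJ_\sigma/L^2.$$

Derivatives of this exponent cost at most $Ce^{CJ_\sigma/L^2}$. The shift $2\pi\rho_{j+1}n'$ adds at most $CJ_\sigma/L^4$ in (B3), and the Coulomb factor absorbs the last term there. Removing the pair gains $e^{-2\nu}$. For large $C_1$ the total is at most $CL^{-2}\|K\|$.

*Small polymers without vortices.* Gauge $n$ to zero near $X$. Let $F=\mathbb EK(X)$ and $x_0\in X$. By rotation invariance,

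$$F(\theta,\chi)=F(\tilde\theta,\tilde\chi),\qquad\tilde\theta=\theta-\theta_{x_0},\qquad\tilde\chi=\chi e^{-i\theta_{x_0}}.$$

Measure $\tilde\theta$ and $\tilde\chi$ at scale $j$, and their variations at scale $j+1$. They and their first three derivatives are then $O(L^{-1})$ and $O(L^{-d_\chi})$ respectively, up to a factor $1+Q_{j+1}^{1/2}$. By (B3), powers of this factor are absorbed by $e^{\kappa Q_{j+1}}$.

Expand $F$ to second order at zero. The constant cancels against $c(X)$, and the term linear in $\tilde\theta$ vanishes by conjugation. The terms $\tilde\theta\tilde\chi$ and $\tilde\chi^2$, and the Taylor remainder, are $O(L^{-2-\sigma/2})\|K\|$. At the same cost we may replace $\tilde\theta$ by $(x-x_0)\cdot\nabla\theta_{x_0}$, and $\tilde\chi$ by its value at $x_0$. What remains is a quadratic form in $\nabla\theta_{x_0}$, of size $O(L^{-2})\|K\|$, and a multiple of $\mathrm{Re}\,\bar\chi_{x_0}e^{i\theta_{x_0}}$, of size $O(L^{-d_\chi})\|K\|$.

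Now average over $x_0\in X$ and sum over $X$. Only $O(L)$ small polymers cross the boundary of a block at scale $j+1$, and they contribute $O(L^{-\sigma/2})\|K\|$. Up to this error, $U$ is a single block and each $x_0\in U$ receives the sum over all small $X\ni x_0$. By lattice symmetry, the resulting coefficients do not depend on $x_0$, and the quadratic form is isotropic.

We obtain bounded multiples of $O_{j+1}^s$ and $O_{j+1}^h$, which define $\mathfrak l_jK$. All remaining terms define $\mathcal C_jK$, and $\|\mathcal C_j\|\le1/8$ for large $L$ and $D$. This proves (8).

The construction respects the stated symmetries. Finally, $K'(U)$ involves only polymers inside $U$, while $\mathfrak l_j$ and $e_j$ involve only small polymers. These do not wrap around the torus, which gives independence of $N$.

## Appendix C: Gaussian line and flow coefficients

Set $y=0$, so that there are no vortices. Restricting (B4) to one block $\Box$ at scale $j$ and iterating gives

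$$1+K_j(\Box)=\text{const}\times\mathbb E_{<j}\,e^{V},\qquad V=\sum_{\Box_0\subset\Box}\big(s_0O_0^s+h_0O_0^h\big)(\Box_0).\tag{C1}$$

**Proof of (b).** Take $h_0=0$ and a small complex $s_0=\hat s$. Differentiate the logarithm of (C1) twice at $\theta=0$, along the linear function $x_1/(\ell_j\sqrt{J_\sigma})$. The right side is a Gaussian integral, and $\|\nabla\Gamma_{<j}\nabla^*\|\le1$. Hence, uniformly in $j$,

$$s_j=\hat s+O(|\hat s|^2+\|R_j\|+\|K_j\|^2).$$

Together with (8), this proves by induction that $s_j-\hat s$ and $R_j$ are $O(\hat s^2)$. By Cauchy's estimate, their derivatives in $\hat s$ are $O(\hat s)$.

Now compare a general trajectory with this family. After one step, the $s$ coordinates differ by at most $Cd_j$. In a ball of radius $r_0$, the even remainders differ by at most $(1/8+Cr_0)d_j+C\|K_j^-\|^2$. Readjusting $\hat s$ adds $Cr_0d_j$. This gives (9).

**Proof of (c).** We first find the terms of $v_j$ that are of second order in $v_0$. At this order $R_j$ is bounded uniformly in $j$, by (8). Up to $O(1)$, we may therefore read the coefficients from $\frac12\mathrm{Var}_{<j}V$, evaluated at linear $\theta$ and constant $\chi$.

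We use the expansion [18]

$$\Gamma(0)-\Gamma(x)=(2\pi)^{-1}\big(\ln|x|+\gamma_E+\ln\sqrt8\big)+O(|x|^{-2}).$$

It gives $G_0(x)=c_\sigma|x|^{-\varepsilon}(1+O(|x|^{-2}))$.

The $s_0^2$ coefficient of $s_j$ is $O(1)$ by (b). The $h_0^2$ coefficient of $s_j$ is, up to $O(1)$,

$$\frac1{4J_\sigma\ell_j^2}\sum_{x,y\in\Box}|x-y|^2\mathcal J_{<j}(x-y)\,e^{-[\Gamma_{<j}(0)-\Gamma_{<j}(x-y)]/J_\sigma}=\frac{\pi c_\sigma}{2J_\sigma}\ln\ell_j+O(1).$$

The $s_0h_0$ coefficient of $h_j$ is, up to $O(1)$,

$$\frac1{2J_\sigma\ell_j^2}\sum_{x,y\in\Box}|\nabla\Gamma_{<j}(x-y)|^2=\frac{\ln\ell_j}{4\pi J_\sigma}+O(1).$$

In both sums, the bounds of Appendix A let us replace the truncated kernels by the full ones at a cost $O(1)$. The other coefficients vanish by parity. Thus

$$v_j^{(2)}=j\,\mathsf q(v_0)+O(|v_0|^2),\qquad\mathsf q(s,h)=(ah^2,\,bsh).\tag{C2}$$

These coefficients agree with the perturbative flow of Ref. [6].

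Next define $\tilde v_j=v_j+\sum_{i\ge j}\mathfrak l_i\mathcal C_{i-1}\cdots\mathcal C_jR_j$. By (8), $\tilde v_{j+1}=\tilde v_j+\mathsf q_j(\tilde v_j)$ for some quadratic map $\mathsf q_j$, up to errors of the form allowed in (10). By (C2), the quadratic maps $\mathsf B_j=\sum_{i<j}(\mathsf q_i-\mathsf q)$ are uniformly bounded. In the variables $\tilde v_j-\mathsf B_j(\tilde v_j)$, the quadratic term is exactly $\mathsf q$. Rescaling the two components gives (10).

## Appendix D: Free energy and derivation of Eq. (12)

Let $\mathcal F_N=|\Lambda|^{-1}\ln(Z/Z_0)$. If the flow is small up to scale $j$, we claim that for all $N>j$

$$\Big|\mathcal F_N-\sum_{i<j}e_i/\ell_i^2\Big|\le C/\ell_j^2.\tag{D1}$$

For the upper bound, insert (B1) into (7). By (A1), the part of $\kappa Q_j(\Lambda)$ due to $n$ is absorbed by half of the exponent in the weight of $n$. The other half controls the winding sectors at fixed $q$. The Gaussian integral and the sum over $X$ each cost at most $C^{|\Lambda|/\ell_j^2}$.

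For the lower bound, delete the couplings $\mathcal J_i$ with $i\ge j$. This lowers $Z$ because $G_N\ge0$, and it replaces $K_j$ by $K_j^0$. By (9), the flow then stays small up to scale $N-1$. Only $L^2$ blocks remain there. The empty polymer contributes at least $1$ to the integral in (7), and the others contribute $O(\|K_{N-1}\|)$. This proves (D1).

Now replace $\mathcal J_j$ by $\mathcal J_j+tW_j/\ell_{j+1}^2$, with $|t|\le1$. The kernel remains nonnegative and positive definite, and all estimates of Appendix B still apply. Let $\delta_t$ denote the resulting change in any quantity.

The changes $\delta_tK_{j+1}$ and $\delta_te_j$ are analytic in $K_j$. They vanish when $K_j$ does not depend on $\chi$, and their linear parts vanish on $O_j^h$. By parity and regularity, the odd part of the change is $O(|v_j||h_j|)$. The even part is a linear function of $(R_j^+,h_j^2)$, plus $O(|v_j|h_j^2)$.

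During the preceding regular steps, (8) gives

$$R_{i+1}^+=(\mathcal C_iR_i^+)^++h_i^2\,\mathsf n_i+O(|v_i|h_i^2),$$

where $\mathsf n_i$ is bounded and does not depend on the trajectory. This recursion contracts by a factor $1/4$, and $h_{i+1}/h_i=1+O(|v_i|)$. Hence $R_j^+=h_j^2\mathsf r_j+O(|v_j|h_j^2)$, where $\mathsf r_j$ is the $h_0^2$ coefficient of $R_j^+$ at $y=s_0=0$.

At later scales $i\le j+n$, the even part of $\delta_tK_i$ is propagated by the linear maps $\mathcal L$, whose products are bounded. The nonlinear terms add $O(5^{i-j}|v_j|h_j^2)$, and the perturbed flow stays in the ball. In the free energy these errors carry weights $L^{-2(i-j)}$, so they are summable. Applying (D1) at scale $j+n$ gives

$$\ell_j^2\,\delta_t\mathcal F_N=h_j^2\,[\mathsf d_j(t)+O(|v_j|)],\tag{D2}$$

where $\mathsf d_j(t)$ does not depend on the trajectory.

By construction, $\mathsf d_j(t)$ is the $h_0^2$ coefficient of $\ell_j^2\sum_{i\ge j}\delta_te_i/\ell_i^2$ at $y=s_0=0$. Expand (7) at scale $N-1$ to this order. The last integral contributes $O(|\Lambda|^{-1})$ to $\delta_t\mathcal F_N$. So $\mathsf d_j(t)$ is the limit, as $N\to\infty$, of the $h_0^2$ coefficient of $\ell_j^2\delta_t\mathcal F_N$. Ordinary perturbation theory gives

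$$\mathsf d_j(t)=\frac t{2L^2}(W_j,G_0).$$

Finally, $\mathcal F_N$ is convex in $t$, with derivative $g(W_j,G_N)/2\ell_{j+1}^2$ at $t=0$. This derivative lies between $-\delta_{-1}\mathcal F_N$ and $\delta_1\mathcal F_N$. Equation (D2) then gives (12).

## Appendix E: Correlation inequalities

The SR weight, summed over $n$, is a periodized Gaussian. It is therefore a positive definite function of $\theta$, and so is the LR weight. Hence $G_N\ge0$.

For monotonicity we use the duplication argument of Ref. [19]. Take two copies, with $\theta=\alpha+\beta$ and $\theta'=\alpha-\beta$, and put $A_\pm=(A\pm A')/2$. The SR action $S_0$ is quadratic in $A$, so

$$S_0(A)+S_0(A')=2S_0(A_+)+2S_0(A_-).$$

Once the parity of $n+n'$ is fixed on each edge, the sums over $n+n'$ and $n-n'$ are independent and identical. For angle differences we have

$$\cos\theta+\cos\theta'=2\cos\alpha\cos\beta,\qquad\cos\theta'-\cos\theta=2\sin\alpha\sin\beta,$$

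and also $A^2-A'^2=4A_+A_-$. Expanding the LR exponential then writes the derivative of $G_N$, with respect to $J$ or any LR coupling, as a sum of squares.

Next consider reflections in lines between sites. Let $\delta\theta$ and $\delta n$ be the differences between the angles, and between the edge variables, of the two columns next to such a line. Summing over the crossing edges gives

$$\sum_l\exp\Big(-\tfrac J2|\delta\theta+2\pi l|^2-E_c|\delta n-\nabla l|^2\Big).$$

This is the periodization of a positive definite function of $(\delta\theta,\delta n)$, so the SR measure is reflection positive. The LR coupling is reflection positive as well. It is a positive mixture of two-dimensional Yukawa kernels, and hence of kernels $e^{-\lambda|x_1|+ipx_2}$.

We now apply Gaussian domination [20]. For unit spins with a reflection positive reference measure and a reflection positive pair coupling, it bounds the structure factor of each spin component by the inverse dispersion of that coupling. Thus, for $k\ne0$,

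$$0\le\hat G_N(k)\le\frac2{g\sum_{x\ne0}|x|^{-2-\sigma}(1-\cos k\cdot x)}\le\frac C{g|k|^\sigma}.$$

By (A2), $0\le\hat W_j(k)\le C\ell_j^\varepsilon(1+\ell_j|k|)^{-4}$ and $\hat W_j(0)\asymp\ell_j^\varepsilon$. Separating the zero mode in $(W_j,G_N)=|\Lambda|^{-1}\sum_k\hat W_j(k)\hat G_N(k)$ gives (21).

## References

[1] N. Defenu et al., Rev. Mod. Phys. **95**, 035002 (2023).

[2] J. Sak, Phys. Rev. B **8**, 281 (1973).

[3] H. Kunz and C.-E. Pfister, Commun. Math. Phys. **46**, 245 (1976).

[4] G. Giachetti, N. Defenu, S. Ruffo and A. Trombettoni, Phys. Rev. Lett. **127**, 156801 (2021).

[5] G. Giachetti, A. Trombettoni, S. Ruffo and N. Defenu, Phys. Rev. B **106**, 014106 (2022), arXiv:2201.03650.

[6] G. Giachetti, arXiv:2610.10171.

[7] L. Walther, J. Willsher and J. Knolle, Phys. Rev. Lett. **136**, 227102 (2026).

[8] T. Xiao, D. Yao, C. Zhang, Z. Fan and Y. Deng, Chin. Phys. Lett. **42**, 070002 (2025); X. Pan, Z. Fan and Y. Deng, arXiv:2609.39267.

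[9] J. M. Kosterlitz, J. Phys. C **7**, 1046 (1974).

[10] M. A. Cazalilla, F. Sols and F. Guinea, Phys. Rev. Lett. **97**, 076401 (2006); A. M. Lobos, M. Tezuka and A. M. García-García, Phys. Rev. B **88**, 134506 (2013); M. F. Maghrebi, Z.-X. Gong and A. V. Gorshkov, Phys. Rev. Lett. **119**, 023001 (2017).

[11] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).

[12] P. Falco, Commun. Math. Phys. **312**, 559 (2012); arXiv:1311.2237.

[13] J. Park and W. Wu, arXiv:2610.10083.

[14] OpenAI, *Essential Singularity of the Correlation Length in the Planar XY Model*, preprint (2026), github.com/openai/math.

[15] D. Brydges and H.-T. Yau, Commun. Math. Phys. **129**, 351 (1990); J. Dimock and T. R. Hurd, Ann. Henri Poincaré **1**, 499 (2000); D. Brydges, *Lectures on the renormalisation group*, IAS/Park City Math. Ser. **16** (2009).

[16] C. Behan, L. Rastelli, S. Rychkov and B. Zan, Phys. Rev. Lett. **118**, 241601 (2017).

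[17] R. Bauerschmidt, Probab. Theory Relat. Fields **157**, 817 (2013).

[18] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction* (Cambridge University Press, 2010), Sec. 4.4.

[19] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970); for lattice Gaussians, O. Regev and N. Stephens-Davidowitz, SIAM J. Discrete Math. **31**, 749 (2017).

[20] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).
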